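\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\Om}{\Omega}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Div}{\operatorname{Div}}
\allowdisplaybreaks

\begin{document}

\title[Vlasov--Poisson system in confined geometries]{The Vlasov--Poisson System in Lipschitz Domains\\ and in the Four-Dimensional Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

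\begin{abstract}
We study the Vlasov--Poisson system with large data when the particles cannot disperse. On the four-dimensional torus, we prove that every nonnegative compactly supported $C^1$ datum generates a unique global classical solution of the repulsive system. In an arbitrary bounded Lipschitz domain of dimension three or four with specular reflection, we construct global energy-conserving solutions whose velocities and density are bounded on bounded time intervals, although the electric field may be unbounded. The attractive system is covered too, under a smallness condition in dimension four that cannot be dropped in general. The proof resembles a scheme that Deng introduced for the non-cutoff Boltzmann equation, and adapts its treatment of the wall. Level functions are extended to the whole space at the price of a trace estimate, they gain integrability from the transport operator, and an iteration leads to an $L^\infty$ bound. Here the gain comes from Serre's compensated integrability, and the levels are those of a truncated particle energy.
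\end{abstract}
\subjclass[2020]{Primary 35Q83; Secondary 35A01, 35B45, 82D10}
\keywords{Vlasov--Poisson system, global existence, specular reflection, Lipschitz domain, extension, level functions}

\maketitle
\tableofcontents

\section{Introduction}
Around 1990, Pfaffelmoser \cite{Pf}, Lions and Perthame \cite{LP} and Schaeffer \cite{Sch} proved that the Vlasov--Poisson system in $\R^3$ has global classical solutions for large data. The theorem was extended to the torus $\T^3$ by Batt and Rein \cite{BR}, and to smooth convex containers by Hwang and Vel\'azquez \cite{HV}. In 2026 the subject moved again. Wang \cite{Wang} derived a space-time bound for the density from Serre's compensated integrability, Wu \cite{Wu} propagated velocity moments in three-dimensional domains with reflecting walls, and Katriadakis \cite{Kat} proved global well-posedness of the repulsive system in $\R^4$. Section \ref{SecRelated} gives more details.

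\smallskip
To our knowledge, two problems have remained open. The first is global regularity in dimension four without dispersion, that is, on the torus or in a container. The second is the boundedness of the velocities when the wall has re-entrant edges or corners, where the electric field is singular; this is a question already for polyhedra in $\R^3$. In this paper we prove global regularity on $\T^4$, and we construct solutions with bounded velocities in every bounded Lipschitz domain of $\R^3$ or $\R^4$.

\subsection{Model and domain}
Let $d\in\{3,4\}$, and let $\Om$ be either the torus $\T^d=\R^d/\mathbb Z^d$ or a bounded Lipschitz domain of $\R^d$. The distribution function $f(t,x,v)\ge0$ solves
\begin{gather}
\pa_tf+v\cdot\na_xf+E\cdot\na_vf=0,\qquad f(0,x,v)=f_0(x,v),\label{V}\\
E=-\na_x\phi,\qquad \phi=\ka G\rho,\qquad \rho=\int_{\R^d}f\,dv.\label{P}
\end{gather}
The force is \emph{repulsive} if $\ka=1$ and \emph{attractive} if $\ka=-1$. In a domain, $u=Gg$ is the solution in $H^1_0(\Om)$ of $-\Delta u=g$. On the torus, it is the solution with zero mean of $-\Delta u=g-\int_\Om g$. The energy is
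\[
\mathcal H=\frac12\iint|v|^2f\,dxdv+\frac\ka2\int_\Om|\na\phi|^2\,dx,
\]
where $\iint$ denotes integration over $\Om\times\R^d$.

In a domain, the outward unit normal $n(x)$ exists almost everywhere on $\pa\Om$. We impose the \emph{specular reflection} condition on the trace $\ga f$:
\begin{equation}\label{spec}
\ga f(t,x,v)=\ga f(t,x,R_xv),\qquad R_xv=v-2(v\cdot n(x))n(x).
\end{equation}

Write $D=\pa_t+v\cdot\na_x+E\cdot\na_v$. Given $E\in L^\infty(0,T;L^1(\Om))$, a \emph{weak solution} of \eqref{V} and \eqref{spec} on $[0,T]$ is a pair $(f,\ga f)$ with the following properties. Both functions are nonnegative, bounded, and zero for large $|v|$. The map $t\mapsto f(t)$ is weakly-$*$ continuous, $f(0)=f_0$, and \eqref{spec} holds almost everywhere. Finally,
\begin{equation}\label{Green}
\Big[\iint f\Phi\,dxdv\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\iint f\,D\Phi\,dxdvdt-\int_{t_1}^{t_2}\!\int_{\pa\Om\times\R^d}\ga f\,\Phi\,(v\cdot n)\,dSdvdt
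\end{equation}
for all $0\le t_1\le t_2\le T$ and $\Phi\in C^1([0,T]\times\overline\Om\times\R^d)$. On the torus the last term is absent. By \eqref{spec}, it also vanishes whenever $\Phi$ depends on $v$ only through $|v|$.

\subsection{Notations, weight function and level functions}
We write $\|\cdot\|_q$ for the norm of $L^q(\Om)$ and $\|\cdot\|_{L^pL^q}$ for that of $L^p(0,T;L^q(\Om))$, and we set $Q=(0,T)\times\Om$. The notation $a\lesssim b$ means $a\le Cb$; the dependence of $C$ is stated in each section. With $\jv=(1+|v|^2)^{1/2}$, the current and the moments are
\[
j=\int_{\R^d}vf\,dv,\qquad m_k=\int_{\R^d}\jv^kf\,dv .
\]

Fix $\theta\in C_c^\infty((-\frac14,\frac14))$ with $0\le\theta\le1$ and $\theta=1$ on $[-\frac18,\frac18]$. The \emph{truncated particle energy} $w^2$, with $w>0$, is defined by
\begin{equation}\label{weight}
w^2=\jv^2+2\phi\,\theta\big(\phi/\jv^2\big).
\end{equation}
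Fix also $\chi\in C_c^\infty((\frac14,4))$ with $0\le\chi\le1$ and $\chi=1$ on $[\frac12,2]$. The letter $\lam$ always runs over $\{1,2,4,\dots\}$. We put
\begin{equation}\label{level}
\chi_\lam=\chi(w/\lam),\qquad \rho_\lam=\int_{\R^d}f\chi_\lam\,dv,
\end{equation}
and call $f\chi_\lam$ the \emph{level function} of level $\lam$.

\subsection{Main result: periodic box}
Below, $c_\Om>0$ is a constant that depends only on $\Om$; it is fixed in Lemma \ref{LemEnergy}.

\begin{Thm}[Global regularity on $\T^4$]\label{ThmTorus}
Let $\Om=\T^4$ and $0\le f_0\in C^1_c(\T^4\times\R^4)$.
\begin{enumerate}
\item If $\ka=1$, then \eqref{V}--\eqref{P} has a unique solution $f\in C^1([0,\infty)\times\T^4\times\R^4)$ whose velocity support is bounded on bounded time intervals.
\item If $\ka=-1$, the maximal solution in this class can have a finite lifespan only if its kinetic energy is unbounded. It is global if $\|f_0\|_{L^1}\|f_0\|_{L^\infty}\le c_\Om$.
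\end{enumerate}
\end{Thm}

\subsection{Main result: reflection boundary}
\begin{Thm}[Bounded velocities in Lipschitz domains]\label{ThmDomain}
Let $d\in\{3,4\}$, let $\Om\subset\R^d$ be a bounded Lipschitz domain, and let $\ka=\pm1$. Let $0\le f_0\in L^\infty(\Om\times\R^d)$ vanish for $|v|>P_0$. If $d=4$ and $\ka=-1$, assume $\|f_0\|_{L^1}\|f_0\|_{L^\infty}\le c_\Om$. Then \eqref{V}--\eqref{spec} has a weak solution on $[0,\infty)$ such that:
\begin{enumerate}
\item $0\le f\le\|f_0\|_{L^\infty}$, and the mass and the energy $\mathcal H$ are conserved;
\item for every $T>0$ there is $P=P(\Om,T,P_0,\|f_0\|_{L^\infty})<\infty$ with
\begin{equation}\label{support}
f(t,x,v)=0\qquad\text{for }0\le t\le T,\ |v|>P.
\end{equation}
\end{enumerate}
In particular, $\rho\in L^\infty((0,T)\times\Om)$ for every $T>0$.
\end{Thm}

No convexity, and no compatibility condition on $f_0$, is required. Remark \ref{RemVirial} shows that the smallness condition for $d=4$, $\ka=-1$ cannot be removed.

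\subsection{Main difficulties and idea of the proof}
The computations in this subsection are only for orientation.

\subsubsection{Level functions and extension to the whole space}
Our argument resembles, and in its treatment of the wall adapts, the plan by which Deng \cite{Deng} obtained $L^\infty$ bounds for the non-cutoff Boltzmann equation in a bounded domain without following reflected trajectories. There, the level functions are continued outside the domain, and a trace lemma for level functions pays for the boundary terms. A whole-space estimate for the transport operator then gives a gain of integrability, and De Giorgi's iteration concludes.

In our problem $f$ is bounded from the start, and what must be bounded is the energy of the particles. So we cut $f$ along the levels of $w$ instead of the levels of $f$. In place of the velocity averaging lemma we use Serre's inequality \cite{Serre}, as Wang \cite{Wang} did. Since this inequality allows measures as sources, the extension by zero can replace the forward-backward extension of \cite{Deng}. The source created on the wall is the pressure of the level function, which is bounded in Lemma \ref{LemTrace}.

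\subsubsection{The loss caused by confinement}
Let $d=4$, and let $\mu_\lam\lesssim\lam^{-2}$ be the mass of level $\lam$. In $\R^4$, Serre's inequality gives roughly $\int\!\!\int\rho_\lam^{7/4}\lesssim\lam\mu_\lam^{5/4}$. In a bounded region, a particle of speed $\lam$ makes about $T\lam$ crossings, and the bound becomes $T\lam^2\mu_\lam^{5/4}$. For $N_\lam=\|\rho_\lam\|_{L^2L^{8/5}}$ this gives $N_\lam\lesssim T^{1/2}\lam^{-1/2}$. The work done on level $\lam$ by the field of level $\ell$ is then bounded by
\[
\lam N_\lam N_\ell\lesssim T(\lam/\ell)^{1/2}.
\]
For $\ell=\lam$ this is as large as the total energy, so the confined problem is critical for this estimate. For $\ell\ll\lam$ the bound is too large to be of use.

\subsubsection{The particle energy}
The remedy is the identity $D(|v|^2+2\phi)=2\pa_t\phi$. Since $\pa_t\phi=-\ka G\na\cdot j$, the speed that enters is that of the particles producing the field, and not that of the particle feeling it. The bound above is replaced by
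\[
N_\lam\,\ell N_\ell\lesssim T(\ell/\lam)^{1/2},
\]
which is summable over $\ell\le\lam$. This allows us to close an estimate for the third moment on a time interval whose length depends only on $\Om$ and on the bounds for $f$ and the kinetic energy. The truncation in \eqref{weight} makes $w$ comparable to $\jv$ whatever the sign of $\phi$, and it produces only lower-order errors.

\subsubsection{Singular fields}
In a general Lipschitz domain one cannot expect $E\in L^r$ for a fixed $r>3$, even if $\rho$ is smooth \cite{JK}. The usual moment inequality needs $E\in L^r$ for large $r$. By contrast, $\pa_t\phi$ solves an equation with data in divergence form, and De Giorgi's truncation method bounds it in $L^\infty$ in any domain. Our iteration therefore improves the integrability of $\pa_t\phi$, and it never uses $E$ beyond $L^{8/3}$.

\subsection{Related works}\label{SecRelated}
\subsubsection{The Cauchy problem and the periodic problem}
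We refer to \cite{Rein} for the three-dimensional theory, and to \cite{Pal,CC} for moments on $\T^3$. In dimensions $d\ge4$, Horst \cite{Horst} proved blow-up for attractive data of negative energy. The attractive problem in $\R^4$ is studied in \cite{LMR}, and small repulsive solutions in $\R^d$, $d\ge4$, in \cite{Pank}. The large-data theorem in $\R^4$ is due to Katriadakis \cite{Kat}, who also treats Vlasov--Riesz equations. Theorem \ref{ThmTorus} removes the need for dispersion.

\subsubsection{Domains with boundary}
Global weak solutions, without a bound on the velocities, are constructed in \cite{BA,Weck}. Classical solutions are obtained in \cite{Guo94} for a half-space and in \cite{HV,CI} for smooth convex domains. The closest work to Theorem \ref{ThmDomain} is that of Wu \cite{Wu}. It propagates all moments of order $k>2$ for the three-dimensional specular--Dirichlet problem, and it allows gyroscopic forces and velocity diffusion. We know of no earlier bound of the form \eqref{support} for general Lipschitz domains, or for bounded domains in dimension four.

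\subsubsection{Compensated integrability and energy weights}
Serre proved his inequality in \cite{Serre} and applied it to the Vlasov--Poisson system in \cite{Serre2}. Its combination with $f\in L^\infty$ to bound the density in space-time is taken from Wang \cite{Wang}. Weighted mass-momentum tensors, and a finite iteration between moments and integrability, appear in Wu \cite{Wu}. Weights built from a particle energy are familiar from the plasma-charge model \cite{DMS}, and trading the force for $\pa_t\phi$ is a device of Guo \cite{Guo12}. What we add is the use of the levels of the self-consistent energy \eqref{weight} inside Serre's inequality, and the critical estimate of Section \ref{SecThird}.

\subsection{Discussions}
We do not prove uniqueness or smoothness of the solutions in Theorem \ref{ThmDomain}. Our bound on the velocities depends on $T$. The method gives nothing for $d\ge5$. It also does not cover diffuse reflection, for which $f\in L^\infty$ is not known a priori.

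\subsection{Outline of the paper}
\begin{itemize}
\item Section \ref{SecTool} collects the estimates for the weight and the potential, and Serre's inequality.
\item Section \ref{SecExt} extends the level functions to the whole space and proves their gain of integrability.
\item Section \ref{SecThird} contains the critical estimate of the third moment.
\item Section \ref{SecIter} iterates up to the bound on the velocities.
\item Sections \ref{SecTorus} and \ref{SecDomain} prove Theorems \ref{ThmTorus} and \ref{ThmDomain}.
\end{itemize}

\section{Toolbox}\label{SecTool}
All exponents below are those of dimension four. They are also admissible in dimension three, so both cases are treated together.

\subsection{The weight function}
\begin{Lem}\label{LemWeight}
Let $\phi\in C^1([0,T]\times\overline\Om)$ and $E=-\na\phi$. Then $w$ is $C^1$ and depends on $v$ only through $|v|$. Moreover, $\frac12\jv^2\le w^2\le\frac32\jv^2$ and
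\begin{equation}\label{Dw}
|D(w^2)|\le C\cS,\qquad \cS:=|\pa_t\phi|+|E|\jv\1_{\{\jv^2<8|\phi|\}},
\end{equation}
with an absolute constant $C$.
\end{Lem}
\begin{proof}
We have $w^2=H(\jv^2,\phi)$ with $H(s,p)=s+2p\theta(p/s)$. Here $|H-s|\le s/2$, and $H_s,H_p$ are bounded. Since $D\jv^2=2v\cdot E$ and $D\phi=\pa_t\phi-v\cdot E$,
\[
D(w^2)=H_p\,\pa_t\phi+(2H_s-H_p)\,v\cdot E .
\]
For $|p|\le s/8$ we have $H_s=1$ and $H_p=2$, so the last term vanishes there.
\end{proof}

It follows that $\lam/5\le\jv\le6\lam$ on the support of $\chi_\lam$, and that at every point some $\chi_\lam$ equals $1$. If $0\le f\le L$, then $\int_{\jv\le R}f\,dv\le CLR^4$ for all $R>0$, because $d\le4$ and the integral vanishes for $R<1$. Hence, with constants depending on $L$ and $k$,
\begin{equation}\label{basic}
\rho_\lam\lesssim\lam^4,\qquad m_k\lesssim\sum_\lam\lam^k\rho_\lam\quad(k\ge0),\qquad \rho\lesssim m_k^{4/(k+4)}\quad(k>0).
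\end{equation}
The last bound is obtained by optimizing $R$ in $\rho\le CLR^4+R^{-k}m_k$.

\subsection{Potential estimates}
We use the theorem of Jerison and Kenig \cite[Theorem 0.5]{JK} in the following form. If $\Om\subset\R^d$, $d\ge3$, is a bounded Lipschitz domain and $\frac32\le p\le3$, then
\begin{equation}\label{JK}
-\Delta:W^{1,p}_0(\Om)\to W^{-1,p}(\Om)\quad\text{is an isomorphism.}
\end{equation}

\begin{Lem}\label{LemG}
Let $g$ be a bounded function and $J$ a bounded vector field on $\Om$. With constants depending only on $\Om$ and the exponents,
\begin{align}
&\|\na Gg\|_{12/5}\lesssim\|g\|_{3/2},&&\|\na Gg\|_{8/3}\lesssim\|g\|_{8/5},\label{G1}\\
&\|Gg\|_s\lesssim\|g\|_q\quad\big(1<q<2,\ \tfrac1s=\tfrac1q-\tfrac12\big),&&\|Gg\|_\infty\lesssim\|g\|_q\quad(q>2),\label{G2}\\
&\|G\na\cdot J\|_r\lesssim\|J\|_q\quad\big(\tfrac85\le q\le3,\ \tfrac1r=\tfrac1q-\tfrac14\big),&&\|G\na\cdot J\|_\infty\lesssim\|J\|_q\quad(q>4).\label{G3}
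\end{align}
\end{Lem}
\begin{proof}
On the torus, the kernels of $G$ and $\na G$ are bounded by $C|x|^{2-d}$ and $C|x|^{1-d}$ on $[-\frac12,\frac12]^d$. All the bounds follow from the inequalities of Young and of Hardy--Littlewood--Sobolev.

In a domain, the maximum principle bounds the Green function by $C|x-y|^{2-d}$, which gives \eqref{G2} in the same way. For the pairs $(q,r)=(\frac32,\frac{12}5)$ and $(\frac85,\frac83)$, the dual Sobolev embedding gives $L^q\subset W^{-1,r}$, so \eqref{JK} with $p=r$ gives \eqref{G1}. The first bound in \eqref{G3} follows from \eqref{JK} with $p=q$ and $W^{1,q}_0\subset L^r$. The second is the De Giorgi--Stampacchia estimate, which holds for $q>d$ in every bounded domain \cite[Theorem 8.16]{GT}.
\end{proof}

\subsection{Regular solutions}
Let $\eta_\ve$, $0<\ve\le1$, be a nonnegative even mollifier. In a domain we define
\[
G_\ve g=\eta_\ve*G(\eta_\ve*g).
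\]
Here functions on $\Om$ are extended by zero before each convolution, and are restricted to $\Om$ before $G$ is applied. A \emph{regular solution} on $[0,T]$ means:
\begin{itemize}
\item on the torus, a nonnegative $C^1$ solution of \eqref{V}--\eqref{P} with bounded velocity support;
\item in a domain, a weak solution $f\in C([0,T];L^1)$ of \eqref{V} and \eqref{spec} with $E=-\na\phi$ and $\phi=\ka G_\ve\rho$, for some $\ve\in(0,1]$.
\end{itemize}

\begin{Lem}\label{LemReg}
For a regular solution, $\phi\in C^1([0,T]\times\overline\Om)$. At each time, and uniformly in $\ve$, the bounds \eqref{G1}--\eqref{G3} hold with
\[
\na Gg,\quad Gg,\quad G\na\cdot J,\quad g,\quad J\qquad\text{replaced by}\qquad E,\quad\phi,\quad\pa_t\phi,\quad\rho,\quad m_1 .
\]
\end{Lem}
\begin{proof}
On the torus, $\pa_t\rho=-\na\cdot j$ and $|j|\le m_1$. In a domain, take $\Phi=\eta_\ve(y-x)$ in \eqref{Green}. The boundary term vanishes, so $\pa_t(\eta_\ve*\rho)=-\na\cdot(\eta_\ve*j)$ and
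\begin{equation}\label{phit}
\pa_t\phi=-\ka\,\eta_\ve*G\na\cdot(\eta_\ve*j).
\end{equation}
Since $\rho,j\in C([0,T];L^1)$, the potential is $C^1$. The extension by zero of a function in $H^1_0(\Om)$ lies in $H^1(\R^d)$, so $E=-\ka\,\eta_\ve*\na G(\eta_\ve*\rho)$. Convolution with $\eta_\ve$ does not increase any $L^q$ norm, and Lemma \ref{LemG} applies.
\end{proof}

\begin{Lem}\label{LemEnergy}
There is $c_\Om>0$ with the following property. Let $f$ be a regular solution with $f\le L=\|f_0\|_{L^\infty}$, and let $f_0=0$ for $|v|>P_0$. If $d=4$ and $\ka=-1$, assume $\|f_0\|_{L^1}L\le c_\Om$. Then $\sup_t\|m_2(t)\|_1\le K$ with $K=K(\Om,L,P_0)$.
\end{Lem}
\begin{proof}
Put $\rho^\ve=\eta_\ve*\rho$ in a domain and $\rho^\ve=\rho$ on the torus, and let
\[
W=\int_\Om\rho^\ve G\rho^\ve\,dx=\|\na G\rho^\ve\|_2^2=\ka\int_\Om\rho\phi\,dx.
\]
The choice $\Phi=1$ in \eqref{Green} gives conservation of mass. The choice $\Phi=|v|^2+2\phi$ gives
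\[
\frac d{dt}\Big(\iint|v|^2f\,dxdv+2\ka W\Big)=2\int_\Om\rho\,\pa_t\phi\,dx=\ka\frac{dW}{dt},
\]
by the symmetry of $G$. Therefore
\begin{equation}\label{cons}
\mathcal K(t)+\ka W(t)=\mathcal K(0)+\ka W(0),\qquad\mathcal K:=\iint|v|^2f\,dxdv.
\end{equation}
By Sobolev's inequality, $0\le W\le C_\Om\|\rho\|_{2d/(d+2)}^2$. This settles the case $\ka=1$. For $\ka=-1$, use $\rho\le CL^{2/(d+2)}(\int|v|^2f\,dv)^{d/(d+2)}$ and interpolate with the mass. If $d=3$ we get $W\le C(\Om,L,P_0)\mathcal K^{1/2}$. If $d=4$ we get
\[
W\le C_\Om\|\rho\|_1^{1/2}\|\rho\|_{3/2}^{3/2}\le C'_\Om(\|f_0\|_{L^1}L)^{1/2}\mathcal K,
\]
and we take $c_\Om=(2C_\Om')^{-2}$. In both cases \eqref{cons} bounds $\mathcal K$.
\end{proof}

\subsection{Compensated integrability}
We index the variables $(t,x)\in\R^{1+d}$ by $0,1,\dots,d$. For a matrix field $A$ we write $(\Div A)_i=\sum_{l=0}^d\pa_lA_{il}$, and $\|\cdot\|_{\mathcal M}$ is the total variation of a measure.

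\begin{Thm}[Serre {\cite[Theorem 2.3]{Serre}}]\label{ThmSerre}
Let $A$ be a bounded, compactly supported field of symmetric positive semidefinite $(1+d)\times(1+d)$ matrices on $\R^{1+d}$. If $\Div A$ is a finite measure, then
\[
\int_{\R^{1+d}}(\det A)^{1/d}\,dtdx\le C_d\|\Div A\|_{\mathcal M}^{1+1/d}.
\]
\end{Thm}
This is the cited theorem on a ball that contains the support of $A$. We use it in the following form, which is the mechanism of \cite{Wang}.

\begin{Lem}\label{LemSerre}
Let $0\le g\le L$ be compactly supported in $\R^{1+d}\times\R^d$. With $z=(1,v)$, put $A=\int z\otimes z\,g\,dv$ and $\varrho=\int g\,dv$. Suppose that $\|(\Div A)_0\|_{\mathcal M}\le a$ and $\sum_{i\ge1}\|(\Div A)_i\|_{\mathcal M}\le b$, with $a,b>0$. Then
\[
\int_{\R^{1+d}}\varrho^{1+3/d}\,dtdx\le C_dL^{2/d}a^{1/d}b .
\]
\end{Lem}
\begin{proof}
At a point where $\varrho>0$, let $u$ and $\Sigma$ be the mean and the covariance matrix of the probability density $g/\varrho$. Then $\Sigma$ is positive definite and $\det A=\varrho^{d+1}\det\Sigma$. By Chebyshev's inequality, at least half of the mass lies in the ellipsoid $\{(v-u)\cdot\Sigma^{-1}(v-u)\le2d\}$. So $\varrho\le C_dL(\det\Sigma)^{1/2}$, and $\det A\ge c_dL^{-2}\varrho^{d+3}$.

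For $\tau>0$, let $\Lambda=\operatorname{diag}(\tau,1,\dots,1)$ and $B(s,x)=\Lambda A(s/\tau,x)\Lambda$. Then
\[
\int(\det B)^{1/d}\,dsdx=\tau^{1+2/d}\int(\det A)^{1/d}\,dtdx,\qquad\|\Div B\|_{\mathcal M}\le\tau(\tau a+b).
\]
Apply Theorem \ref{ThmSerre} to $B$ with $\tau=b/a$.
\end{proof}

\section{Extension to the whole space and level-function estimates}\label{SecExt}
In Sections \ref{SecExt}--\ref{SecIter}, $f$ is a regular solution on $[0,T]$ such that
\begin{equation}\label{H}
0\le f\le L,\qquad\sup_{0\le t\le T}\|m_2(t)\|_1\le K.
\end{equation}
In this section and the next, constants depend only on $\Om,L,K$ and the exponents. In particular they do not depend on $\ve$, $T$ or $\lam$. For $k\ge3$ we define
\[
X_k=\sup_{0\le t\le T}\|m_k(t)\|_1+\int_0^T\!\iint f\jv^{k-2}\cS\,dxdvdt,\qquad R_k=\int_Q|E||\phi|^{(k+3)/2}\,dxdt.
\]
For each level we define
\begin{align*}
\mu_\lam&=\sup_{0\le t\le T}\|\rho_\lam(t)\|_1,&a_\lam&=\mu_\lam+\int_0^T\!\iint f|D\chi_\lam|\,dxdvdt,\\
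Z_\lam&=\int_Q\rho_\lam^{7/4}\,dxdt,&b_\lam&=\lam a_\lam+T\lam^2\mu_\lam+\int_Q|E|\rho_\lam\,dxdt .
\end{align*}
The numbers $a_\lam$ and $b_\lam$ measure the mass and the momentum exchanged by level $\lam$. Since the velocity support is bounded, all these quantities are finite, and $\rho_\lam=0$ for large $\lam$. This justifies the absorption arguments below.

\subsection{Moment inequality}
\begin{Lem}\label{LemMoment}
For $k\ge3$,
\begin{gather}
X_k\lesssim\|m_k(0)\|_1+\int_Q|\pa_t\phi|\,m_{k-2}\,dxdt+R_k,\label{Xk}\\
\mu_\lam\le a_\lam\lesssim\lam^{-k}X_k,\qquad\mu_\lam\lesssim\lam^{-2}.\label{alam}
\end{gather}
Moreover, $\sup_t\|E(t)\|_{12/5}\lesssim1$, and $R_k\lesssim T$ if $k\le4$.
\end{Lem}
\begin{proof}
Take $\Phi=w^k$ in \eqref{Green}. There is no boundary term, and $|D(w^k)|\lesssim\jv^{k-2}\cS$ by Lemma \ref{LemWeight}. Hence $X_k\lesssim\|m_k(0)\|_1+\int_0^T\!\iint f\jv^{k-2}\cS$. Since
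\[
\int f\jv^{k-1}\1_{\{\jv^2<8|\phi|\}}\,dv\lesssim|\phi|^{(k-1)/2}|\phi|^2,
\]
we obtain \eqref{Xk}. Next, $D\chi_\lam=\chi'(w/\lam)D(w^2)/(2\lam w)$, and $\jv$ is comparable to $\lam$ on the support of $\chi_\lam$. So $\chi_\lam\lesssim\lam^{-k}\jv^k$, $\chi_\lam\lesssim\lam^{-2}\jv^2$ and $|D\chi_\lam|\lesssim\lam^{-k}\jv^{k-2}\cS$, which gives \eqref{alam}.

By \eqref{basic} and \eqref{H}, $\|\rho\|_{3/2}\lesssim1$. Lemma \ref{LemReg} gives $\|E\|_{12/5}+\|\phi\|_6\lesssim1$. For $k\le4$ we have $|\phi|^{(k+3)/2}\le1+|\phi|^{7/2}$, and H\"older's inequality with $\frac5{12}+\frac7{12}=1$ gives $R_k\lesssim T$.
\end{proof}

\subsection{The trace lemma for level functions}
Let $\Om$ be a Lipschitz domain. The pressure of level $\lam$ on the wall is
\[
p_\lam(t,x)=\int_{\R^d}\ga f\,\chi_\lam\,(v\cdot n)^2\,dv\ge0.
\]
The function $\ga f\,\chi_\lam$ is invariant under $v\mapsto R_xv$. Therefore
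\begin{equation}\label{flux}
\int_{\R^d}\ga f\,\chi_\lam\,(v\cdot n)\,dv=0,\qquad\int_{\R^d}\ga f\,\chi_\lam\,v\,(v\cdot n)\,dv=p_\lam n.
\end{equation}

\begin{Lem}\label{LemTrace}
We have $\int_0^T\int_{\pa\Om}p_\lam\,dSdt\lesssim b_\lam$.
\end{Lem}
\begin{proof}
Since $\Om$ is bounded and Lipschitz, there is a smooth vector field $\tilde n$ on $\overline\Om$ with $\tilde n\cdot n\ge1$ almost everywhere on $\pa\Om$; see \cite[Lemma 1.5.1.9]{Gris}. Take $\Phi=\chi_\lam\,\tilde n\cdot v$ in \eqref{Green}. By \eqref{flux},
\[
\int_0^T\!\!\int_{\pa\Om}p_\lam\,\tilde n\cdot n\,dSdt=-\Big[\iint f\chi_\lam\,\tilde n\cdot v\Big]_0^T+\int_0^T\!\iint f\Big\{(\tilde n\cdot v)D\chi_\lam+\chi_\lam\big(v\cdot(v\cdot\na)\tilde n+\tilde n\cdot E\big)\Big\}.
\]
We have $|v|\le6\lam$ on the support of $\chi_\lam$. So the right-hand side is at most a constant times $\lam a_\lam+T\lam^2\mu_\lam+\int_Q|E|\rho_\lam$.
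\end{proof}

\subsection{Extension and gain of integrability}
\begin{Prop}\label{PropGain}
In a Lipschitz domain and on the torus,
\begin{equation}\label{gain}
Z_\lam\lesssim a_\lam^{1/4}b_\lam .
\end{equation}
\end{Prop}
\begin{proof}
We may assume $\mu_\lam>0$. It suffices to prove
\begin{equation}\label{gaind}
\int_Q\rho_\lam^{1+3/d}\,dxdt\lesssim a_\lam^{1/d}b_\lam.
\end{equation}
For $d=4$ this is \eqref{gain}. For $d=3$, we have $Z_\lam\le(\int_Q\rho_\lam)^{1/4}(\int_Q\rho_\lam^2)^{3/4}$ and $\int_Q\rho_\lam\le T\mu_\lam\le b_\lam$, so \eqref{gain} follows again.

\smallskip\noindent{\bf Step 1. Lipschitz domain.}
Let $g=\1_Qf\chi_\lam$ be the extension of the level function by zero, and let $A=\int z\otimes z\,g\,dv$ with $z=(1,v)$. For $\psi\in C_c^\infty(\R^{1+d})$, take $\Phi=\psi\chi_\lam z_i$ in \eqref{Green}. With the convention $E_0=n_0=0$, and using \eqref{flux}, we get
\begin{multline}\label{DivA}
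\int_{\R^{1+d}}\sum_{l=0}^dA_{il}\,\pa_l\psi\,dtdx=\Big[\iint f\chi_\lam z_i\psi\,dxdv\Big]_0^T\\
-\int_0^T\!\iint\psi f\,\big(z_iD\chi_\lam+\chi_\lam E_i\big)\,dxdvdt+\int_0^T\!\!\int_{\pa\Om}\psi\,p_\lam n_i\,dSdt .
\end{multline}
For $i=0$ this gives $\|(\Div A)_0\|_{\mathcal M}\le2a_\lam$. For $i\ge1$, Lemma \ref{LemTrace} gives $\|(\Div A)_i\|_{\mathcal M}\lesssim b_\lam$. Now \eqref{gaind} follows from Lemma \ref{LemSerre}.

\smallskip\noindent{\bf Step 2. Torus.}
Regard $f\chi_\lam$ as a periodic function on $\R^d$. Fix $\zeta\in C_c^\infty(\R^d)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[0,1]^d$. Split $[0,T]$ into at most $1+T\lam$ intervals $I$ of length at most $1/\lam$. For each of them, let $A^I$ be the tensor of $g=\1_I(t)\zeta(x)f\chi_\lam$.

The divergence of $A^I$ is computed as in \eqref{DivA}. There is no wall term, but there is the new term $\1_I\int z_i(v\cdot\na\zeta)f\chi_\lam\,dv$. Its integral is $O(|I|\lam\mu_\lam)$ for $i=0$ and $O(|I|\lam^2\mu_\lam)$ for $i\ge1$. Since $|I|\lam\le1$, we have $\|(\Div A^I)_0\|_{\mathcal M}\lesssim a_\lam$ and, for $i\ge1$,
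\[
\|(\Div A^I)_i\|_{\mathcal M}\lesssim b^I:=\lam\mu_\lam+\lam\int_I\iint f|D\chi_\lam|\,dxdvdt+\int_I\int_\Om|E|\rho_\lam\,dxdt .
\]
Lemma \ref{LemSerre} gives $\int_I\int_\Om\rho_\lam^{1+3/d}\lesssim a_\lam^{1/d}b^I$. Finally,
\[
\sum_Ib^I\le(1+T\lam)\lam\mu_\lam+\lam a_\lam+\int_Q|E|\rho_\lam\,dxdt\le2b_\lam,
\]
which proves \eqref{gaind}.
\end{proof}

We shall combine \eqref{gain} with interpolation between $L^1$ and $L^{7/4}$. Let $r\ge\frac73$ and $r'=r/(r-1)$. Then $\|\rho_\lam\|_{r'}\le\|\rho_\lam\|_1^{1-7/(3r)}\|\rho_\lam\|_{7/4}^{7/(3r)}$, and so
\begin{equation}\label{interp}
\|\rho_\lam\|_{L^{3r/4}L^{r'}}\le\mu_\lam^{1-\frac7{3r}}Z_\lam^{\frac4{3r}}.
\end{equation}
For $r=\frac83$ we obtain
\begin{equation}\label{Nlam}
N_\lam:=\|\rho_\lam\|_{L^2L^{8/5}}\le\mu_\lam^{1/8}Z_\lam^{1/2},\qquad\int_Q|E|\rho_\lam\,dxdt\le\|E\|_{L^2L^{8/3}}N_\lam .
\end{equation}

\section{The critical estimate of the third moment}\label{SecThird}
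\begin{Prop}\label{PropThird}
There is $C=C(\Om,L,K)$ such that, for every $T>0$ and every regular solution on $[0,T]$ satisfying \eqref{H},
\[
\sup_{0\le t\le T}\|m_3(t)\|_1+\|E\|_{L^2L^{8/3}}^2+\|\pa_t\phi\|_{L^2L^{8/3}}^2\le e^{C(1+T)}\big(1+\|m_3(0)\|_1\big).
\]
\end{Prop}
\begin{proof}
{\bf Step 1. Reduction to a sum over levels.}
Assume first $T\le1$, and set
\[
S=\sum_\lam\lam N_\lam,\qquad Y=\big(1+\|m_3(0)\|_1+S^2\big)^{1/2}.
\]
By \eqref{basic} and Lemma \ref{LemReg},
\begin{equation}\label{byS}
\|\pa_t\phi\|_{L^2L^{8/3}}+\|E\|_{L^2L^{8/3}}\lesssim\|m_1\|_{L^2L^{8/5}}\lesssim S.
\end{equation}
The exponents $\frac83$ and $\frac85$ are conjugate, so \eqref{Xk} with $k=3$ gives $X_3\lesssim Y^2$. Then \eqref{alam} gives
\begin{equation}\label{amu}
\mu_\lam\le a_\lam\lesssim Y^2\lam^{-3},\qquad\mu_\lam\lesssim\lam^{-2}.
\end{equation}
Since $\rho_\lam\lesssim\lam^4$, we also have the crude bound
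\begin{equation}\label{crude}
N_\lam\lesssim\mu_\lam^{5/8}\lam^{3/2}\lesssim\lam^{1/4}.
\end{equation}
Together with $N_\lam\le Y/\lam$, it improves the bound on the field:
\begin{equation}\label{EY}
\|E\|_{L^2L^{8/3}}\lesssim\sum_\lam N_\lam\lesssim\sum_\lam\min\{\lam^{1/4},Y\lam^{-1}\}\lesssim Y^{1/5}.
\end{equation}

\smallskip\noindent{\bf Step 2. Estimate of one level.}
By \eqref{Nlam}, \eqref{gain} and \eqref{EY},
\[
N_\lam^2\lesssim(\mu_\lam a_\lam)^{1/4}\big(\lam a_\lam+T\lam^2\mu_\lam+Y^{1/5}N_\lam\big).
\]
Young's inequality absorbs the last $N_\lam$ and gives
\[
\lam N_\lam\lesssim\lam^{3/2}\mu_\lam^{1/8}a_\lam^{5/8}+T^{1/2}\lam^2\mu_\lam^{5/8}a_\lam^{1/8}+Y^{1/5}\lam\,\mu_\lam^{1/4}a_\lam^{1/4}.
\]
We insert \eqref{amu}. In the first and third terms we use $\mu_\lam\lesssim\lam^{-2}$, and in the second term we use both bounds on $\mu_\lam$. The result is
\begin{equation}\label{onelevel}
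\lam N_\lam\lesssim Y^{5/4}\lam^{-5/8}+T^{1/2}\min\big\{Y^{1/4}\lam^{3/8},\,Y^{3/2}\lam^{-1/4}\big\}+Y^{7/10}\lam^{-1/4}.
\end{equation}

\smallskip\noindent{\bf Step 3. Summation.}
For $\lam\le Y^{2/3}$ we use \eqref{crude}; these levels contribute $O(Y^{5/6})$ to $S$. For $\lam>Y^{2/3}$ we use \eqref{onelevel}. Its first term sums to $O(Y^{5/4-5/12})=O(Y^{5/6})$, and its third term to $O(Y^{7/10})$. The two expressions inside the minimum are both equal to $Y$ at $\lam=Y^2$, so the second term sums to $O(T^{1/2}Y)$. Since $Y\ge1$,
\[
S\le C_0\big(T^{1/2}Y+Y^{5/6}\big),\qquad C_0=C_0(\Om,L,K)\ge1.
\]
Let $T_0=(2C_0)^{-2}$. If $T\le T_0$, then
\[
Y^2\le1+\|m_3(0)\|_1+\tfrac12Y^2+2C_0^2Y^{5/3},
\]
and therefore $Y^2\lesssim1+\|m_3(0)\|_1$. By \eqref{byS} and $X_3\lesssim Y^2$, this proves the proposition for $T\le T_0$.

The time $T_0$ and the constants depend only on $\Om,L,K$, and \eqref{H} holds on all of $[0,T]$. For general $T$, we apply the result on consecutive intervals of length at most $T_0$ and add the estimates.
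\end{proof}

\section{\texorpdfstring{$L^\infty$}{L infty} estimate of the velocities}\label{SecIter}
In this section we assume, in addition to \eqref{H}, that $f_0=0$ for $|v|>P_0$. Constants may now depend on $\Om,L,K,T,P_0$ and the exponents, but not on $\ve$ or $\lam$. By Proposition \ref{PropThird},
\begin{equation}\label{start}
\|E\|_{L^2L^{8/3}}+\|\pa_t\phi\|_{L^2L^{8/3}}\lesssim1.
\end{equation}

\subsection{Energy inequality for level functions}
For $k\ge3$, put $\beta_k=\min\{\frac54k-2,\frac34k\}$.

\begin{Lem}\label{LemZ}
For $k\ge3$, we have $Z_\lam\lesssim(1+X_k)^{5/4}\lam^{-\beta_k}$.
\end{Lem}
\begin{proof}
By \eqref{Nlam}, \eqref{start} and $\mu_\lam\le a_\lam$, we have $b_\lam\lesssim\lam^2a_\lam+a_\lam^{1/8}Z_\lam^{1/2}$. Then \eqref{gain} gives $Z_\lam\lesssim\lam^2a_\lam^{5/4}+a_\lam^{3/8}Z_\lam^{1/2}$, and hence
\[
Z_\lam\lesssim\lam^2a_\lam^{5/4}+a_\lam^{3/4}.
\]
It remains to insert $a_\lam\lesssim\lam^{-k}X_k$.
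\end{proof}

\begin{Lem}\label{LemStep}
\begin{enumerate}
\item Let $k\ge3$ and $X_k\lesssim1$. Then $\|m_1\|_{L^q(Q)}\lesssim1$ whenever $\frac74\le q<\frac15(7+\beta_k)$.
\item Let $\frac83\le r<\infty$, $\frac1p+\frac4{3r}\le1$ and $3\le k<\frac32r$. If $\|\pa_t\phi\|_{L^pL^r}\lesssim1$ and $R_k\lesssim1$, then $X_k\lesssim1$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Since $\rho_\lam\lesssim\lam^4$, Lemma \ref{LemZ} gives $\int_Q\rho_\lam^q\lesssim\lam^{4q-7}Z_\lam\lesssim\lam^{4q-7-\beta_k}$. By \eqref{basic},
\[
\|m_1\|_{L^q(Q)}\lesssim\sum_\lam\lam^{5-(7+\beta_k)/q}\lesssim1.
\]

(2) By \eqref{interp}, \eqref{alam} and Lemma \ref{LemZ},
\[
\lam^{k-2}\|\rho_\lam\|_{L^{3r/4}L^{r'}}\lesssim(1+X_k)^{1-\frac2{3r}}\,\lam^{-2+\frac{7k-4\beta_k}{3r}}.
\]
Here $7k-4\beta_k=\max\{2k+8,4k\}$. This is less than $6r$, because $k<\frac32r$ and $8\le3r$. So the exponent of $\lam$ is negative, and by \eqref{basic},
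\[
\|m_{k-2}\|_{L^{3r/4}L^{r'}}\lesssim(1+X_k)^{1-\frac2{3r}}.
\]
H\"older's inequality in \eqref{Xk} gives $X_k\lesssim(1+X_k)^{1-2/(3r)}$. Since $X_k$ is finite, $X_k\lesssim1$.
\end{proof}

\subsection{The iteration}
\begin{Thm}[A priori bound on the velocities]\label{ThmApriori}
Let $f$ be a regular solution on $[0,T]$ satisfying \eqref{H}, with $f_0=0$ for $|v|>P_0$. Then there is $P=P(\Om,L,K,T,P_0)$, independent of $\ve$, such that $f(t,x,v)=0$ for $0\le t\le T$ and $|v|>P$.
\end{Thm}
\begin{proof}
{\bf Step 1. Moments of order less than four.}
By \eqref{start} and Lemma \ref{LemMoment}, Lemma \ref{LemStep}(2) applies with $p=2$ and $r=\frac83$. Thus $X_k\lesssim1$ for $3\le k<4$. By \eqref{basic}, $\sup_t\|\rho\|_q\lesssim1$ for every $q<2$. By Lemma \ref{LemReg}, $\sup_t\|\phi\|_s\lesssim1$ for every $s<\infty$. Since $\sup_t\|E\|_{12/5}\lesssim1$, we conclude that $R_k\lesssim1$ for every $k\ge3$.

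\smallskip\noindent{\bf Step 2. Higher moments.}
Suppose that $X_k\lesssim1$ for all $3\le k<k_*$, where $k_*\ge4$. Then $\beta_{k_*}=\frac34k_*$, and $\beta_k$ is continuous in $k$. By Lemma \ref{LemStep}(1),
\begin{equation}\label{qstar}
\|m_1\|_{L^q(Q)}\lesssim1\qquad\text{for }\ \tfrac74\le q<q_*:=\tfrac1{20}(28+3k_*).
\end{equation}
If also $q\le3$, Lemma \ref{LemReg} gives $\|\pa_t\phi\|_{L^qL^r}\lesssim1$ with $\frac1r=\frac1q-\frac14$. Since $q\ge\frac74$, we have $r>\frac83$ and
\[
\frac1q+\frac4{3r}=\frac7{3q}-\frac13\le1.
\]
So Lemma \ref{LemStep}(2) gives $X_k\lesssim1$ for $3\le k<\frac32r$. We perform this step four times, letting $q$ approach $\min\{q_*,3\}$ each time:
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c}
k_*&q_*&\text{limit of }r&\text{new range of }k\\\hline
4&2&4&k<6\\
6&23/10&92/17&k<138/17,\ \text{hence }k<8\\
8&13/5&52/7&k<78/7,\ \text{hence }k<11\\
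11&61/20&12&k<18
\end{array}
\]
For $k_*=18$, \eqref{qstar} holds with $q_*=\frac{41}{10}>4$. Also, $X_5\lesssim1$ and \eqref{basic} give $\sup_t\|\rho\|_{9/4}\lesssim1$. By the two $L^\infty$ bounds in Lemma \ref{LemReg},
\begin{equation}\label{final}
\sup_{0\le t\le T}\|\phi(t)\|_\infty+\int_0^T\|\pa_t\phi(t)\|_\infty\,dt\lesssim1.
\end{equation}

\smallskip\noindent{\bf Step 3. The top level vanishes.}
Define the $C^1$ function
\[
h=|v|^2+2\phi-P_0^2-2\|\phi(0)\|_\infty-2\int_0^t\|\pa_t\phi(s)\|_\infty\,ds .
\]
Then $Dh\le0$, and $h\le0$ on the support of $f_0$. Take $\Phi=(\max\{h,0\})^2$ in \eqref{Green}. There is no boundary term, so $\iint f\Phi\,dxdv\le0$ at every time. Thus $f=0$ almost everywhere on $\{h>0\}$. By \eqref{final}, this set contains $\{|v|>P\}$ for some $P\lesssim1$.
\end{proof}

\section{Global existence in the periodic box}\label{SecTorus}
\subsection{Local nonlinear theory}
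The following lemma is classical; see \cite{Rein} for $\R^3$. We recall the proof, since we need it on $\T^4$.

\begin{Lem}\label{LemLocal}
Let $f_0\in C^1_c(\T^4\times\R^4)$ satisfy $0\le f_0\le L$ and $f_0=0$ for $|v|>P_0$, with $P_0\ge1$. There is $T_1=T_1(L,P_0)>0$ such that \eqref{V}--\eqref{P} has a regular solution on $[0,T_1]$. Regular solutions are unique on any interval, and satisfy $f\le L$.
\end{Lem}
\begin{proof}
We use the standard bounds
\[
\|\na Gg\|_\infty\le C\|g\|_\infty,\qquad\|\na^2Gg\|_\infty\le C(1+\|g\|_\infty)\log(e+\|\na g\|_\infty).
\]
Let $f^0=f_0$, and let $f^{i+1}$ solve \eqref{V} with the field of $f^i$. Then $0\le f^i\le L$. The radii of the velocity supports satisfy $P^{i+1}(t)\le P_0+CL\int_0^t(P^i)^4\,ds$. Hence $P^i\le2P_0$ on $[0,T_1]$, for some $T_1=T_1(L,P_0)$.

On this interval, $y^i=\log(e+\|\na_{x,v}f^i\|_{L^\infty})$ satisfies $y^{i+1}(t)\le y^0+C\int_0^ty^i\,ds$. So $y^i\le y^0e^{Ct}$, and the gradients are bounded uniformly in $i$. It follows that
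\[
\|f^{i+1}(t)-f^i(t)\|_{L^\infty}\le C\int_0^t\|f^i(s)-f^{i-1}(s)\|_{L^\infty}\,ds,
\]
and $f^i$ converges uniformly to a solution $f$ that is Lipschitz in $(x,v)$. By Schauder estimates, $E\in C([0,T_1];C^{1,1/2})$. Therefore the characteristic flow is $C^1$, and so is $f$. The same estimate of differences gives uniqueness. Finally, $f$ is constant along characteristics.
\end{proof}

\subsection{Proof of Theorem \ref{ThmTorus}}
Let $[0,T^*)$ be the maximal interval of existence. Suppose that $T^*<\infty$ and that the kinetic energy is bounded on $[0,T^*)$. Then \eqref{H} holds on every $[0,T]$, $T<T^*$, with the same $L$ and $K$. The constants in Section \ref{SecIter} can be taken nondecreasing in $T$. So Theorem \ref{ThmApriori} bounds the velocity support uniformly on $[0,T^*)$. By Lemma \ref{LemLocal}, the solution extends beyond $T^*$, which is a contradiction.

Hence $T^*<\infty$ forces the kinetic energy to be unbounded. Lemma \ref{LemEnergy} excludes this if $\ka=1$, or if $\ka=-1$ and $\|f_0\|_{L^1}\|f_0\|_{L^\infty}\le c_\Om$. \qed

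\section{Global existence for the reflection boundary}\label{SecDomain}
In this section $\Om$ is a bounded Lipschitz domain, $f_0$ is as in Theorem \ref{ThmDomain}, and $L=\|f_0\|_{L^\infty}$.

\subsection{The linear equation with reflection}
We use the following results of Boyer \cite{Boyer}; see also \cite[Section VI.1]{BF}. Let $\mathcal O\subset\R^N$ be a bounded Lipschitz domain with outward normal $\nu$. Let $U$ be a continuous, divergence-free vector field on $[0,T]\times\overline{\mathcal O}$, uniformly Lipschitz in the space variable.
\begin{itemize}
\item Every bounded distributional solution of $\pa_tu+U\cdot\na u=0$ belongs to $C([0,T];L^1(\mathcal O))$. It has a unique trace $\ga u\in L^\infty(|U\cdot\nu|\,dSdt)$ for which Green's formula holds.
\item For $\beta\in C^1(\R)$, the function $\beta(u)$ is a solution with trace $\beta(\ga u)$.
\item For bounded initial data and bounded data on $\{U\cdot\nu<0\}$, there is a unique bounded solution.
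\end{itemize}
The second property gives the comparison principle, both for solutions and for their traces.

\begin{Lem}\label{LemLinear}
Let $E$ be the restriction to $\overline\Om$ of a field in $C([0,T];C^1(\overline B))$, where $B$ is a ball containing $\overline\Om$. Then \eqref{V} and \eqref{spec} have a unique weak solution. It belongs to $C([0,T];L^1)$ and satisfies $f,\ga f\le L$. Both $f$ and $\ga f$ vanish for $|v|>P_0+t\|E\|_{L^\infty}$.
\end{Lem}
\begin{proof}
Take $U=(v,E)$ and $\mathcal O=\Om\times\{|v|<R\}$, with $R=P_0+T\|E\|_{L^\infty}+1$. Let $f^0$ be the solution with initial value $f_0$ and zero inflow. Let $f^{i+1}$ be the solution with initial value $f_0$, with inflow $\ga f^i(t,x,R_xv)$ for $x\in\pa\Om$, and with zero inflow for $|v|=R$. By comparison, $f^i$ and $\ga f^i$ are nondecreasing in $i$ and take values in $[0,L]$.

The function $\Phi=(\max\{|v|-P_0-t\|E\|_{L^\infty},0\})^2$ satisfies $D\Phi\le0$ and is invariant under $R_x$. By Green's formula and induction on $i$, both $f^i$ and $\ga f^i$ vanish where $\Phi>0$. The monotone limit satisfies \eqref{spec} and \eqref{Green}, so it is a weak solution.

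If $u$ is the difference of two weak solutions, take $R$ larger than both velocity supports. Then $u^2$ is a solution whose trace satisfies \eqref{spec}. Green's formula with $\Phi=1$ gives $u=0$.
\end{proof}

\begin{Lem}\label{LemWeak}
Let $(f_i,\ga f_i)$ be weak solutions on $[0,T]$ with initial value $f_0$ and fields $E_i$. Assume that they are bounded by $L$, that the $f_i$ vanish for $|v|>P$, and that $E_i$ is bounded in $L^\infty L^1$. Then, along a subsequence, $f_i(t)$ converges weakly-$*$ for every $t$, and $\ga f_i$ converges weakly-$*$. If moreover $E_i\to E$ in $L^1(Q)$, the limit is a weak solution with field $E$.
\end{Lem}
\begin{proof}
Formula \eqref{Green}, with $\Phi$ supported in $\{|v|>P\}$, shows that $\ga f_i=0$ there. For $\Phi\in C^1_c(\Om\times\R^d)$, it shows that the functions $t\mapsto\iint f_i\Phi\,dxdv$ are uniformly Lipschitz. The theorems of Arzel\`a--Ascoli and Banach--Alaoglu give the subsequence and the weak-$*$ continuity of the limit. Condition \eqref{spec} is preserved by weak-$*$ limits. In \eqref{Green}, the only nonlinear term is the product of a weakly-$*$ convergent factor and a strongly convergent one.
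\end{proof}

\subsection{The regularized nonlinear equation}
\begin{Lem}\label{LemApprox}
For every $\ve\in(0,1]$ and $T>0$, there is a regular solution on $[0,T]$ with initial value $f_0$ and with $f,\ga f\le L$.
\end{Lem}
\begin{proof}
The operator $G_\ve$ maps $L^1(\Om)$ into $C^3(\overline B)$, with some norm $C_\ve$. Let $\mathcal C$ be the closed ball of radius $C_\ve\|f_0\|_{L^1}$ in $C([0,T];C^2(\overline B))$. For $\phi\in\mathcal C$, let $f$ be given by Lemma \ref{LemLinear} with $E=-\na\phi$, and put $\mathcal T\phi=\ka G_\ve\rho$.

Since mass is conserved, $\mathcal T$ maps $\mathcal C$ into itself, and its image is bounded in $C([0,T];C^3(\overline B))$. The velocity supports are bounded uniformly over $\mathcal C$. So, by the computation \eqref{phit}, $\pa_t\mathcal T\phi$ is bounded in $C([0,T];C^2(\overline B))$. Thus $\mathcal T(\mathcal C)$ is relatively compact.

Let $\phi_i\to\phi$ in $\mathcal C$. By Lemma \ref{LemWeak} and the uniqueness in Lemma \ref{LemLinear}, the corresponding solutions converge weakly-$*$ at every time. Hence $\mathcal T\phi_i\to\mathcal T\phi$ pointwise, and in norm by compactness. Schauder's theorem gives a fixed point of $\mathcal T$.
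\end{proof}

\subsection{Proof of Theorem \ref{ThmDomain}}
For $i\ge1$, let $f_i$ be the solution of Lemma \ref{LemApprox} on $[0,i]$ with $\ve=1/i$. By Lemma \ref{LemEnergy}, it satisfies \eqref{H} with $K$ independent of $i$. Fix $T>0$. By Theorem \ref{ThmApriori}, there is $P=P(\Om,T,P_0,L)$ such that $f_i=0$ for $t\le T$ and $|v|>P$, for all $i\ge T$. By Lemma \ref{LemMoment}, $E_i$ is bounded in $L^\infty(0,T;L^2(\Om))$.

Lemma \ref{LemWeak} and a diagonal argument give a subsequence along which $f_i(t)\rightharpoonup f(t)$ weakly-$*$ for every $t\ge0$, and the traces converge weakly-$*$. The limit satisfies \eqref{support} and $0\le f\le L$. Since the velocity supports are uniformly bounded, $\eta_{1/i}*\rho_i(t)\rightharpoonup\rho(t)$ weakly in $L^2(\Om)$ for every $t$. The embedding $L^2(\Om)\subset H^{-1}(\Om)$ is compact. Hence
\[
\na G\big(\eta_{1/i}*\rho_i(t)\big)\to\na G\rho(t)\quad\text{and}\quad E_i(t)\to E(t)=-\ka\na G\rho(t)\qquad\text{strongly in }L^2(\Om).
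\]
By dominated convergence, $E_i\to E$ in $L^1((0,T)\times\Om)$. So $f$ is a weak solution of \eqref{V}--\eqref{spec}, by Lemma \ref{LemWeak}.

At each time, the mass and the kinetic energy of $f_i$ converge to those of $f$, because the velocity supports are uniformly bounded. The term $W$ in \eqref{cons} converges to $\|\na\phi(t)\|_2^2$ by the strong convergence above. Therefore $f$ conserves mass and energy. \qed

\begin{Rem}\label{RemVirial}
The smallness condition for $d=4$, $\ka=-1$ cannot be removed, as Horst's virial argument \cite{Horst} shows. Let $\Om$ be a ball centered at $0$, and let $f$ be a solution with the properties in Theorem \ref{ThmDomain}. Put $u=G\rho$, so that $E=\na u$. Pohozaev's identity gives $\int_\Om\rho\,x\cdot\na u\,dx\le-\|\na u\|_2^2$. Take $\Phi=|x|^2$ and $\Phi=x\cdot v$ in \eqref{Green}. The first choice has no wall term, and the second contributes $-\int_{\pa\Om\times\R^4}(x\cdot n)\,\ga f\,(v\cdot n)^2\,dSdv\le0$. Hence
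\[
\frac{d^2}{dt^2}\iint|x|^2f\,dxdv\le2\iint|v|^2f\,dxdv-2\|\na u\|_2^2=4\mathcal H.
\]
This is impossible on $[0,\infty)$ if $\mathcal H<0$. Every nonzero datum has negative energy after multiplication by a large constant.
\end{Rem}

\begin{thebibliography}{99}
\bibitem{BR} J. Batt and G. Rein, \emph{Global classical solutions of the periodic Vlasov--Poisson system in three dimensions}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{313} (1991), 411--416.
\bibitem{BA} N. Ben Abdallah, \emph{Weak solutions of the initial-boundary value problem for the Vlasov--Poisson system}, Math. Methods Appl. Sci. \textbf{17} (1994), 451--476.
\bibitem{Boyer} F. Boyer, \emph{Trace theorems and spatial continuity properties for the solutions of the transport equation}, Differential Integral Equations \textbf{18} (2005), 891--934.
\bibitem{BF} F. Boyer and P. Fabrie, \emph{Mathematical Tools for the Study of the Incompressible Navier--Stokes Equations and Related Models}, Springer, 2013.
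\bibitem{CI} L. Cesbron and M. Iacobelli, \emph{Global well-posedness of Vlasov--Poisson-type systems in bounded domains}, Anal. PDE \textbf{16} (2023), 2465--2494.
\bibitem{CC} Z. Chen and J. Chen, \emph{Moments propagation for weak solutions of the Vlasov--Poisson system in the three-dimensional torus}, J. Math. Anal. Appl. \textbf{472} (2019), 728--737.
\bibitem{Deng} D. Deng, \emph{The non-cutoff Boltzmann equation in bounded domains}, arXiv:2308.00494.
\bibitem{DMS} L. Desvillettes, E. Miot and C. Saffirio, \emph{Polynomial propagation of moments and global existence for a Vlasov--Poisson system with a point charge}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{32} (2015), 373--400.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\bibitem{Gris} P. Grisvard, \emph{Elliptic Problems in Nonsmooth Domains}, Pitman, 1985.
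\bibitem{Guo94} Y. Guo, \emph{Regularity for the Vlasov equations in a half space}, Indiana Univ. Math. J. \textbf{43} (1994), 255--320.
\bibitem{Guo12} Y. Guo, \emph{The Vlasov--Poisson--Landau system in a periodic box}, J. Amer. Math. Soc. \textbf{25} (2012), 759--812.
\bibitem{Horst} E. Horst, \emph{On the classical solutions of the initial value problem for the unmodified non-linear Vlasov equation. II}, Math. Methods Appl. Sci. \textbf{4} (1982), 19--32.
\bibitem{HV} H. J. Hwang and J. J. L. Vel\'azquez, \emph{Global existence for the Vlasov--Poisson system in bounded domains}, Arch. Ration. Mech. Anal. \textbf{195} (2010), 763--796.
\bibitem{JK} D. Jerison and C. E. Kenig, \emph{The inhomogeneous Dirichlet problem in Lipschitz domains}, J. Funct. Anal. \textbf{130} (1995), 161--219.
\bibitem{Kat} E. Katriadakis, \emph{Global well-posedness for the four-dimensional repulsive Vlasov--Poisson system and for Vlasov--Riesz equations}, arXiv:2609.09512.
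\bibitem{LMR} M. Lemou, F. M\'ehats and P. Rapha\"el, \emph{Uniqueness of the critical mass blow up solution for the four dimensional gravitational Vlasov--Poisson system}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{24} (2007), 825--833.
\bibitem{LP} P.-L. Lions and B. Perthame, \emph{Propagation of moments and regularity for the $3$-dimensional Vlasov--Poisson system}, Invent. Math. \textbf{105} (1991), 415--430.
\bibitem{Pal} C. Pallard, \emph{Moment propagation for weak solutions to the Vlasov--Poisson system}, Comm. Partial Differential Equations \textbf{37} (2012), 1273--1285.
\bibitem{Pank} S. Pankavich, \emph{Scattering and asymptotic behavior of solutions to the Vlasov--Poisson system in high dimension}, SIAM J. Math. Anal. \textbf{55} (2023); arXiv:2201.09464.
\bibitem{Pf} K. Pfaffelmoser, \emph{Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data}, J. Differential Equations \textbf{95} (1992), 281--303.
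\bibitem{Rein} G. Rein, \emph{Collisionless kinetic equations from astrophysics: the Vlasov--Poisson system}, Handbook of Differential Equations: Evolutionary Equations, Vol. III, Elsevier, 2007, 383--476.
\bibitem{Sch} J. Schaeffer, \emph{Global existence of smooth solutions to the Vlasov--Poisson system in three dimensions}, Comm. Partial Differential Equations \textbf{16} (1991), 1313--1335.
\bibitem{Serre} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234; arXiv:1705.00331.
\bibitem{Serre2} D. Serre, \emph{Compensated integrability. Applications to the Vlasov--Poisson equation and other models of mathematical physics}, J. Math. Pures Appl. \textbf{127} (2019), 67--88.
\bibitem{Wang} Z. Wang, \emph{A critical density estimate for the Vlasov--Poisson system: energy conservation and moment propagation}, arXiv:2607.26840.
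\bibitem{Weck} J. Weckler, \emph{On the initial-boundary-value problem for the Vlasov--Poisson system: existence of weak solutions and stability}, Arch. Rational Mech. Anal. \textbf{130} (1995), 145--161.
\bibitem{Wu} J. Wu, \emph{Moment propagation for the Vlasov--Poisson system with gyroscopic forces, velocity diffusion, and specular reflection}, arXiv:2610.21745.
\end{thebibliography}

\end{document}
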